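\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\title{\bf On the Optimality of the Lov\'asz Number\\ for Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\newcommand\eps{\varepsilon}
\newcommand\Erw{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\conf{\mathcal{C}}
\newcommand\half{\mathcal{H}}
\newcommand\types{\mathcal{T}}
\newcommand\thet{\vartheta}
\newcommand\bthet{\bar\vartheta}
\newcommand\mkc{\mathrm{MC}_k}
\newcommand{\Lovasz}{Lov\'asz}

\spnewtheorem{Algo}[theorem]{Algorithm}{\bfseries}{}
\spnewtheorem*{Hyp}{Hypothesis $\mathrm{H}_t$}{\bfseries}{\itshape}

\begin{document}

\maketitle

\begin{abstract}
On a random graph of large constant average degree $d$, the \Lovasz\ number certifies that the independence number is $O(n/\sqrt d)$ and that the chromatic number is $\Omega(\sqrt d)$. Both bounds miss the truth by a factor of order $\sqrt d/\ln d$. We prove that no polynomial time algorithm improves on either of them by more than an absolute constant factor, provided that planted constraint satisfaction problems with pairwise independent literal values look random at every constant density. Under this hypothesis we construct $O(\sqrt d)$-colorable graphs that are computationally indistinguishable from $G_{n,d/n}$, and likewise for random regular graphs. It follows that $\Theta(\sqrt d/\ln d)$ is the best ratio within which the independence number can be approximated in polynomial expected time. It also follows that above the colorability threshold, deciding $k$-colorability in polynomial expected time requires $d=\Omega(k^2)$. Both statements match algorithms of Coja-Oghlan.\\
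\emph{Topics and key words: \Lovasz\ number, random graphs, graph coloring, refutation, quiet planting, average-case reductions}
\end{abstract}

\section{Introduction and Results}

The \Lovasz\ number $\thet(G)$ is an efficiently computable upper bound on the independence number $\alpha(G)$, and its value $\bthet(G)$ on the complement of $G$ is a lower bound on the chromatic number $\chi(G)$ \cite{Lovasz}. This paper asks whether any other efficiently computable bound does substantially better on sparse random graphs.

Fix a large integer $d$. Throughout, $\GG$ denotes either the binomial random graph $G_{n,d/n}$ or a uniformly random $d$-regular graph on $n$ vertices (with $dn$ even). All our results hold for both models. An event holds \emph{with high probability} (whp.) if its probability tends to $1$ as $n\to\infty$.

Whp.\ $\alpha(\GG)$ is of order $n\ln(d)/d$ and $\chi(\GG)$ is of order $d/\ln d$. Coja-Oghlan \cite{Coja} proved that, in contrast,
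\begin{equation}\label{eqtheta}
\thet(\GG)=\Theta(n/\sqrt d)\qquad\text{and}\qquad\bthet(\GG)=\Theta(\sqrt d)\qquad\text{whp.}
\end{equation}
Building on work of Krivelevich and Vu \cite{Kriv,KrivVu}, he derived two algorithms with a polynomial expected running time. The first approximates the independence number of $G_{n,d/n}$ within $O(\sqrt d/\ln d)$. The second decides $k$-colorability once $d\geq Ck^2$, although $\GG$ ceases to be $k$-colorable already at $d\approx2k\ln k$.

Much sharper estimates of these relaxations are now available, see \cite{BKM,BT} for sparse graphs and \cite{PX} for $G_{n,1/2}$. But no efficient certificate has improved on the orders of magnitude in (\ref{eqtheta}). Our aim is to explain this by a reduction that applies to all polynomial time algorithms. If $\mathrm{P}=\mathrm{NP}$, then $\alpha$ and $\chi$ are themselves efficiently computable, so some hypothesis is needed.

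\subsubsection{The hypothesis.}
Two sequences of random objects are \emph{indistinguishable} if every randomized polynomial time algorithm accepts them with probabilities that differ by $o(1)$.

Let $q$ be a prime, and let $x_1,\ldots,x_N$ be variables over $\FF_q$. A \emph{literal} is an expression $x_i+s$ with $s\in\FF_q$. An assignment $\xi\in\FF_q^N$ gives this literal the \emph{value} $\xi_i+s$. Thus each element of $\FF_q$ is the value of exactly $N$ of the $qN$ literals. A \emph{clause} is a $q$-tuple $(\ell_z)_{z\in\FF_q}$ of literals. The \emph{random formula} $\Phi_q(N,m)$ consists of $m$ clauses whose literals are all independent and uniform.

For $2\leq t<q$, the \emph{planted formula} $\Phi^*_{q,t}(N,m)$ is obtained by choosing a uniformly random assignment $\xi$, which is kept secret, and then $m$ independent clauses as follows.
\begin{itemize}
\item With probability $1/2$, let $(y_z)_{z\in\FF_q}$ be the table of values of a uniformly random polynomial of degree less than $t$. Otherwise let $y\in\FF_q^q$ be uniform.
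\item Independently for each $z$, choose $\ell_z$ uniformly among the literals of value $y_z$.
\end{itemize}
So for $t=2$ a clause asserts that the values of its literals lie on a line, and half of the clauses are noise.

\begin{Hyp}
For every sufficiently large prime $q$ and every fixed integer $\Delta\geq1$, the formulas $\Phi_q(N,\Delta N)$ and $\Phi^*_{q,t}(N,\Delta N)$ are indistinguishable as $N\to\infty$.
\end{Hyp}

In a planted clause any $t$ of the values $y_z$ are independent and uniform. Hence $\mathrm H_2$ is a special case of the general conjecture that noisy constraint satisfaction problems with a pairwise independent clause distribution are hard at every constant density. For three Boolean literals per clause this conjecture goes back to Feige \cite{Feige} and Alekhnovich \cite{Alekhnovich}. Barak, Kindler, and Steurer \cite{BKS} formulated it for the refutation of general predicates, and Feldman, Perkins, and Vempala \cite{FPV} studied the planted form for general Boolean clause distributions. We need the planted form over non-Boolean alphabets.

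The known efficient refutation algorithms need about $N^{(t+1)/2}$ clauses \cite{AOW}, and at constant density sum-of-squares refutations need degree $\Omega(N)$ \cite{KMOW,Tulsiani}. Moreover, $\mathrm H_t$ implies $\mathrm H_{t+1}$: in each clause, add $az^t$ to $\ell_z$ for a fresh uniform $a\in\FF_q$. Thus the hypotheses get weaker as $t$ grows.

\subsubsection{The optimality of $\thet$ and $\bthet$.}
Our main result says that under $\mathrm H_2$ the bounds (\ref{eqtheta}) are best possible up to a constant factor.

\begin{theorem}\label{Thm_Main}
Assume $\mathrm H_2$. There is an absolute constant $c$ such that the following holds for every sufficiently large fixed $d$ and every polynomial time computable function $F$.
\begin{enumerate}
\item[i.] If $F(G)\geq\alpha(G)$ for all graphs $G$, then $F(\GG)\geq n/(c\sqrt d)$ whp.
\item[ii.] If $F(G)\leq\chi(G)$ for all graphs $G$, then $F(\GG)\leq c\sqrt d$ whp.
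\end{enumerate}
\end{theorem}

Both $F$ and the exponent of its running time may depend on $d$. We deduce Thm.~\ref{Thm_Main} from the case $t=2$ of the following construction.

\begin{theorem}\label{Thm_Plant}
Let $t\geq2$ and assume $\mathrm H_t$. There is a constant $C_t$ such that for every sufficiently large fixed $d$ there is a random graph $\GG^*$ with the following properties.
\begin{enumerate}
\item[i.] $\GG^*$ and $\GG$ are indistinguishable.
\item[ii.] $\GG^*$ can be sampled in polynomial expected time, together with a proper coloring that uses at most $C_t\,d^{1-1/t}$ colors.
\end{enumerate}
\end{theorem}

In particular, if $\mathrm H_t$ holds for even one $t$, then every efficient certificate misses $\alpha(\GG)$ and $\chi(\GG)$ by a power of $d$.

The earlier evidence for the optimality of (\ref{eqtheta}) concerns restricted classes of algorithms. The closest work is that of Bandeira, Banks, Kunisky, Moore, and Wein \cite{BBKMW}. They propose a distribution on $d$-regular graphs of chromatic number about $\sqrt d/2$, conjecture that it is hard to tell from the uniform one, and support the conjecture by analyzing particular families of tests. Kunisky and Yu \cite{KY} make a related conjecture about random lifts. Sum-of-squares lower bounds for the independence number of sparse random graphs are proved in \cite{JPRTX,KPX}, and low-degree lower bounds for refuting the colorability of $G_{n,1/2}$ in \cite{KVWX}.

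As for reductions, those in \cite{BKS,Feige} lead from random formulas to structured instances, and they yield worst-case inapproximability. Reductions from planted clique reach independent sets in random graphs of polynomially large degree \cite{BBH}. We know of no previous reduction from a constraint satisfaction hypothesis that gives an unbounded gap for $\alpha$ or $\chi$ on random graphs of constant degree.

The theorem also applies to the size $\mkc(G)$ of a maximum $k$-cut. Coja-Oghlan, Moore, and Sanwalani \cite{CMS} showed that on $G_{n,d/n}$ the semidefinite relaxation of Frieze and Jerrum exceeds $(1-1/k)dn/2$ by $O(n\sqrt d)$, whereas the true excess is $O(n\sqrt{d\ln(k)/k})$. By \cite{Coja}, that relaxation does not capture the factor $\sqrt{\ln(k)/k}$. Under $\mathrm H_2$ no efficient bound does.

\begin{corollary}\label{Cor_Cut}
Assume $\mathrm H_2$, let $d$ be sufficiently large, and let $2\leq k\leq\sqrt d$. If $F$ is computable in polynomial time and $F(G)\geq\mkc(G)$ for all $G$, then whp.
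$$F(\GG)\geq\Big(1-\frac1k\Big)\frac{dn}2+\frac{n\sqrt d}{9c}.$$
\end{corollary}

\subsubsection{Algorithmic consequences.}
We consider algorithms that meet their guarantee on \emph{every} graph and whose expected running time on input $\GG$ is polynomial. The next two theorems show that both algorithms of \cite{Coja} are optimal up to constant factors.

\begin{theorem}\label{Thm_Approx}
Assume $\mathrm H_2$, let $d$ be sufficiently large, and let $r<\sqrt d/(2c\ln d)$. No algorithm with polynomial expected running time on $\GG$ outputs an independent set of size at least $\alpha(G)/r$ for every graph $G$. No such algorithm outputs a proper coloring with at most $r\chi(G)$ colors for every $G$.
\end{theorem}

\begin{theorem}\label{Thm_Decide}
Assume $\mathrm H_2$, let $d$ be sufficiently large, and let $k\geq c\sqrt d$. Unless $\GG$ is $k$-colorable whp., no algorithm decides $k$-colorability in polynomial expected time on $\GG$. In particular, there is no such algorithm if $c\sqrt d\leq k<d/(2\ln d)$.
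\end{theorem}

In terms of $k$, the last range is $(2+o_k(1))k\ln k\leq d\leq k^2/c^2$.

\subsubsection{The method.}
We grow an independent set $I$ by many small exchanges, each of which uses a new planted formula. Attach a random literal to every vertex of $I$, and a clause to every other vertex $u$. Then rewire the graph so that, with few exceptions, the neighbors of $u$ in $I$ carry literals of the clause of $u$.

Now remove from $I$ the vertices whose literal has value $0$. This costs a $1/q$ fraction of $I$. For $t=2$, a fraction of order $q^{-2}$ of all clauses have only literals of value $0$. The corresponding vertices have lost all their neighbors in $I$, and if $q^2\geq Cd$, then most of them can be added to $I$ simultaneously. Gain and loss balance when $|I|$ is of order $n/q$, that is, $n/\sqrt d$.

The rewiring does not use the secret assignment, and with a random formula it leaves the distribution of the graph unchanged. Hence no single exchange can be detected, even by an observer who knows the current set $I$.

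The strategy of hiding a solution in order to rule out certificates is known as quiet planting, cf.\ \cite{BBKMW}. The hybrid argument \cite{GM} and the gradual exposure of a random configuration \cite{Wormald} are standard tools. The new ingredient is the exchange step.

\subsubsection{Organization.}
Sec.~\ref{Sec_Pre} collects the facts about $\GG$ that we need. The exchange step is analyzed in Sec.~\ref{Sec_Round}, and Sec.~\ref{Sec_Plant} iterates it to prove Thm.~\ref{Thm_Plant}. The remaining results are derived in Sec.~\ref{Sec_Algo}.

\subsubsection{Notation.}
The vertex set is $V=\{1,\ldots,n\}$. In a multigraph, $e(S)$ is the number of edges inside $S$, and $\deg_S(v)$ is the number of edges from $v$ to $S$, a loop counting twice. A set $S$ is independent if $e(S)=0$. We write $A(G)$ for the adjacency matrix, $J$ for the all-ones matrix, and $\|\cdot\|$ for the spectral norm. In the proofs, $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with all other parameters fixed. We ignore the exponentially small errors that arise when uniform and Poisson variables are simulated with fair coins in polynomial time.

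\section{Preliminaries}\label{Sec_Pre}

Given a degree sequence, attach the corresponding number of \emph{half-edges} to each vertex, and let $\half$ be the set of all half-edges. A \emph{configuration} is an involution $\rho$ of $\half$ without fixed points. Its pairs $\{h,\rho h\}$ are the edges of a multigraph on $V$.

We define a random multigraph $M_0$ as follows. In the regular case, $M_0$ comes from a uniformly random configuration with all degrees equal to $d$. In the binomial case, put $\lambda=d/(n-d)$ and draw a Poisson number of edges with mean $\lambda n^2/2$, all endpoints being independent and uniform. Then the edge multiplicities are independent Poisson variables, with mean $\lambda$ for pairs and $\lambda/2$ for loops. Note that $\lambda/(1+\lambda)=d/n$. In both cases the following holds (cf.\ \cite{Wormald}).
\begin{itemize}
\item Given its degree sequence, $M_0$ is distributed as the multigraph of a uniformly random configuration.
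\item The probability that $M_0$ is simple tends to a positive constant, and conditioned on being simple, $M_0$ is distributed as $\GG$.
\end{itemize}

Let $V_0$ be the set of vertices of degree at most $2d$. For a sufficiently large absolute integer $c_0$, we call a simple graph $G$ \emph{tame} if
\begin{enumerate}
\item[T1.] $\|A(G[V_0])-\frac dnJ\|\leq c_0\sqrt d$, and
\item[T2.] every non-empty subgraph of $G[V\setminus V_0]$ has a vertex of degree at most $3$.
\end{enumerate}
Both conditions can be checked in polynomial time. Applying T1 to the indicator vector of a set, we obtain
\begin{equation}\label{eqsparse}
2e(S)\leq\Big(\frac{d|S|}n+c_0\sqrt d\Big)|S|\qquad\text{for all }S\subset V_0.
\end{equation}

\begin{lemma}\label{Lemma_Tame}
If $d$ is sufficiently large, then $\GG$ is tame whp.
\end{lemma}
\begin{proof}
In the regular case $V_0=V$, and Friedman's theorem \cite{Friedman} gives $\|A(\GG)-\frac dnJ\|\leq2\sqrt{d-1}+1$ whp.

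Consider $G_{n,d/n}$. By the Chernoff bound and Chebyshev's inequality, whp.\ $|V\setminus V_0|\leq2\mathrm e^{-d/3}n\leq n/(2d^2)$. Le, Levina, and Vershynin \cite{LLV}, extending a result of Feige and Ofek \cite{FO}, proved that whp.\ the following holds with an absolute constant $C$. If all edges at some set of at most $10n/d$ vertices are deleted, and the resulting graph has maximum degree at most $2d$, then its adjacency matrix $A'$ satisfies $\|A'-\Erw A(G_{n,d/n})\|\leq C\sqrt d$. We apply this to $V\setminus V_0$ and pass to the principal submatrix on $V_0$. This gives T1.

The expected number of sets of some size $s\leq n/(2d^2)$ that span at least $2s$ edges is at most
$$\sum_{1\leq s\leq n/(2d^2)}\Big(\frac{\mathrm en}s\Big)^s\Big(\frac{\mathrm esd}{4n}\Big)^{2s}
=\sum_{1\leq s\leq n/(2d^2)}\Big(\frac{\mathrm e^3d^2s}{16n}\Big)^s=o(1).$$
This gives T2.
\qed\end{proof}

We also use the first moment bounds
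\begin{equation}\label{eqalpha}
\alpha(\GG)\leq\frac{2n\ln d}d\quad\text{and hence}\quad\chi(\GG)\geq\frac d{2\ln d}\qquad\text{whp.},
\end{equation}
which hold for large $d$; see \cite{JLR} for the binomial and \cite{Bollobas} for the regular case.

\section{The Exchange Step}\label{Sec_Round}

\subsection{Configurations with Types}\label{Sec_Types}

After a few exchanges the graph is statistically far from $M_0$. To continue, we need an exact description of the randomness that is left in it.

A \emph{typing} is a map $\tau:\half\to\types$, where $\types$ is a finite set with an involution $a\mapsto a^*$. The configurations compatible with $\tau$ form the set
$$\conf(\tau)=\{\rho:\ \tau(\rho h)=\tau(h)^*\text{ for all }h\in\half\}.$$
Our construction maintains a configuration $\rho$ and a growing list of data, which we call the \emph{record}. The record contains the degree sequence, the current typing $\tau$, and all vertex sets defined so far. It does not contain $\rho$. We shall preserve the following invariant.
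\begin{quote}
\textbf{(U)}\quad Given the record, $\rho$ is uniformly distributed on $\conf(\tau)$.
\end{quote}Initially the record is the degree sequence of $M_0$, there is one type, and $\rho$ is uniform.

Let $f$ be a map from $\half$ to a finite set. To \emph{expose} $f$ means to replace $\tau$ by
$$\tau'(h)=\big(\tau(h),f(h),f(\rho h)\big),\qquad\text{where }(a,y,y')^*=(a^*,y',y),$$
and to add $\tau'$ to the record. It follows from the definition that
\begin{equation}\label{eqexpose}
\conf(\tau')=\{\rho'\in\conf(\tau):\ f\circ\rho'=f\circ\rho\}.
\end{equation}
If $f$ is determined by the record, then learning $\tau'$ amounts to learning $f\circ\rho$. Hence (\ref{eqexpose}) shows that exposing such an $f$ preserves (U).

To expose a set $S\subset V$ means to expose the indicator function of the half-edges at $S$. Afterwards the type of a half-edge $h$ tells whether $h$ is at $S$, and whether $\rho h$ is at $S$. We shall only ever replace $\rho$ by another element of $\conf(\tau)$, and $\conf(\tau)$ only shrinks. Therefore:
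\begin{quote}
\textbf{(E)}\quad Once $S$ is exposed, the numbers $\deg_S(v)$, $v\in V$, are determined by the record and never change again.
\end{quote}
In particular, an exposed independent set stays independent.

\subsection{One Round}\label{Sec_One}

Fix a prime $q>t$, an integer $\Delta$, and a number $b\leq q^t/4$. Let $N=\lceil n/\Delta\rceil$. Suppose that (U) holds, and that the record contains sets $I\subset W\subset V_0$ such that
\begin{itemize}
\item $I$ is exposed and independent, and
\item $\deg_W(v)\leq b$ for all $v\in W$, in every configuration from $\conf(\tau)$.
\end{itemize}
We call the half-edges at $I$ \emph{ports}, and their partners under $\rho$ \emph{slots}. As $I$ is independent, no half-edge is both a port and a slot. As $I$ is exposed, the type of a half-edge tells whether it is a port, a slot, or neither. If $a$ is a slot type, then $a^*$ is a port type with the same number of half-edges.

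The following procedure is run with a fresh planted formula $\Phi^*_{q,t}(N,\Delta N)$, which has at least $n$ clauses.

\begin{Algo}\label{Alg_Exchange}\upshape\texttt{Exchange}\\
\emph{Input:} $\rho$, the record, a formula, and its secret assignment $\xi$.\\
\emph{Output:} A new configuration, a new record, and a set $I'\subset W$.
\begin{enumerate}
\item Let $R=\{u\in W\setminus I:\deg_I(u)\leq q\}$. For each $u\in R$, give the slots at $u$, in a fixed order, the first $\deg_I(u)$ literals of the $u$th clause. Give every other slot an independent uniform literal. Give each $v\in I$ an independent uniform literal $\phi(v)$, and pass it on to all ports at $v$.
\item For each slot type $a$, pair the half-edges of types $a$ and $a^*$ anew. First, for each literal $\ell$, choose a uniformly random maximum matching between those slots of type $a$ and those ports of type $a^*$ that carry $\ell$. Then pair the remaining slots of type $a$ with the remaining ports of type $a^*$ uniformly at random.
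\item Let $f(h)$ be the value of the literal of $h$ if $h$ is a slot or a port, and let $f(h)=\bot$ otherwise. Add $\xi$, $\phi$, $f$, and the value vectors $y$ of all clauses to the record. Expose $f$.
\item Let $D$ be the set of all $v\in I$ such that $\phi(v)$ has value $0$. Let $L$ be the set of all $u\in R$ such that the $u$th clause has value vector $0$. Expose $L\cup(I\setminus D)$.
\item Let $U$ be the set of all $u\in L$ with $\deg_{L\cup(I\setminus D)}(u)=0$. Put $I'=(I\setminus D)\cup U$, and expose $I'$.
\end{enumerate}
\end{Algo}

The set $I'$ is independent by construction. Two features of the procedure are essential. First, steps 1 and 2 do not use $\xi$, and the later steps do not change $\rho$. Second, step 3 records only the \emph{values} of the literals of the slots and clauses, not these literals themselves.

\begin{lemma}\label{Lemma_Uniform}
\begin{enumerate}
\item[i.] Suppose that steps 1 and 2 are run with the random formula $\Phi_q(N,\Delta N)$ instead of the planted one. Then, given the old record, the new configuration is uniform on $\conf(\tau)$.
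\item[ii.] When run with the planted formula, \texttt{Exchange} preserves \textup{(U)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the old record. The pairs of $\rho$ that contain no port are left untouched. They are uniformly distributed subject to $\tau$, and they are independent of all choices made in steps 1 and 2. The other pairs of the new configuration form a bijection $\beta$ from the slots to the ports, and it remains to study $\beta$.

Let $\psi(h)$ be the literal of the slot $h$, and let $\pi$ be a permutation of the slots that preserves $\tau$. Step 2 treats slots of the same type and with the same literal alike. Hence for all possible values $\beta_0$, $\psi_0$ we have
\begin{equation}\label{eqequi}
\pr(\beta=\beta_0\circ\pi\mid\psi=\psi_0\circ\pi,\ \phi)=\pr(\beta=\beta_0\mid\psi=\psi_0,\ \phi).
\end{equation}

With the random formula, the literals $\psi(h)$ are independent and uniform given $\phi$. Thus $\psi\circ\pi$ is distributed as $\psi$, and by (\ref{eqequi}) $\beta\circ\pi$ is distributed as $\beta$. Any two bijections compatible with $\tau$ differ by such a permutation $\pi$. This proves i.

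With the planted formula, condition also on $\xi$, $\phi$, $f$, and the value vectors. Then the literals $\psi(h)$ are independent, and $\psi(h)$ is uniform among the $N$ literals of value $f(h)$. By (\ref{eqequi}), $\beta\circ\pi$ is therefore distributed as $\beta$ whenever $\pi$ preserves both $\tau$ and $f$.

Let $\tau'$ be a possible outcome of exposing $f$. By (\ref{eqexpose}), this outcome occurs if and only if the new configuration lies in $\conf(\tau')$. This event imposes no new condition on the untouched pairs, because $f=\bot$ on them. If $\beta_0$ and $\beta_1$ are compatible with $\tau'$, then $\pi=\beta_0^{-1}\circ\beta_1$ preserves $\tau'$, and hence $\tau$ and $f$. So $\beta_0$ and $\beta_1=\beta_0\circ\pi$ are equally likely, and (U) holds after step 3.

The set exposed in step 4 is determined by the record. By (E), the same is true of the set exposed in step 5. Hence both steps preserve (U).
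\qed\end{proof}

\subsection{The Size of the New Independent Set}\label{Sec_Gain}

Let $\gamma$ be the probability that a planted clause has value vector $0$. Then
\begin{equation}\label{eqgamma}
\tfrac12q^{-t}\leq\gamma=\tfrac12q^{-t}+\tfrac12q^{-q}\leq q^{-t},\qquad\text{and thus}\quad\gamma b\leq\tfrac14.
\end{equation}

\begin{lemma}\label{Lemma_Gain}
Let $\eps>0$ and $T$ be constants. Suppose that there are at most $T$ types and that $\Delta\geq9d^2qT/\eps^2$. Then, uniformly over all values of the old record, whp.
$$|I'|\geq\Big(1-\frac2q\Big)|I|+\frac{3|W|}{8q^t}-\eps n.$$
\end{lemma}
\begin{proof}
Condition on the old record and on $\xi$. Let $Z$ be the number of slots that step 2 pairs with a port carrying a different literal. All slots at a vertex $u\in L$ have value $0$, and no port at $I\setminus D$ does. Hence every edge from $L$ to $I\setminus D$ is counted by $Z$. Consequently,
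\begin{equation}\label{eqcount}
|I'|\geq|I|-|D|+|L|-2e(L)-Z.
\end{equation}
We estimate the terms on the right in turn.

\emph{The sets $D$ and $L$.} The numbers $|D|$ and $|L|$ are binomially distributed with means $|I|/q$ and $\gamma|R|$. At most $b|I|$ edges join $I$ and $W\setminus I$, so $|R|\geq|W|-|I|-b|I|/q$. Thus whp.
\begin{equation}\label{eqDL}
|L|-|D|\geq\gamma|W|-\Big(\frac1q+\gamma+\frac{\gamma b}q\Big)|I|-o(n)\geq\gamma|W|-\frac2q|I|-o(n).
\end{equation}
Here we used (\ref{eqgamma}), $t\geq2$, and $q\geq3$.

\emph{The edges inside $L$.} The edges inside $R$ are not changed by step 2, and they are independent of $L$. We first count the loops among them. Consider a half-edge at $R$ whose type has $s$ members. By (U), its partner in the old configuration is uniform over at least $s/2$ half-edges, of which at most $2d$ are at the same vertex. Summing over half-edges and types, we see that the expected number of loops at $R$ is at most $4dT$.

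There are at most $b|W|/2$ other edges inside $R$, and each of them lies inside $L$ with probability $\gamma^2$. As the degrees in $R$ are bounded, the number that do so has variance $O(n)$ given the edges inside $R$. Hence whp.
\begin{equation}\label{eqeL}
2e(L)\leq\gamma^2b|W|+o(n)\leq\gamma|W|/4+o(n).
\end{equation}

\emph{The mismatched slots.} Let $a$ be a slot type with $s_a$ members, and let $\ell$ be a literal. Let $A_{a\ell}$ be the number of slots of type $a$ that carry $\ell$, and let $B_{a\ell}$ be the number of ports of type $a^*$ that carry $\ell$. Since $\sum_\ell A_{a\ell}=\sum_\ell B_{a\ell}=s_a$, we have
$$Z=\frac12\sum_{a,\ell}|A_{a\ell}-B_{a\ell}|.$$
Each single literal of a planted clause is uniform over all $qN$ literals, because its value is uniform. Therefore $A_{a\ell}$ and $B_{a\ell}$ both have mean $s_a/(qN)$.

Furthermore, $A_{a\ell}-B_{a\ell}$ is a signed sum of independent contributions: one from each vertex of $R$, one from each slot outside $R$, and one from each vertex of $I$. As $W\subset V_0$, each contribution lies in $[0,2d]$, so its variance is at most $2d$ times its mean. It follows that $\Erw(A_{a\ell}-B_{a\ell})^2\leq4ds_a/(qN)$.

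We have $\sum_as_a\leq2dn$, and $N\leq2n/\Delta$ for large $n$. So the Cauchy--Schwarz inequality yields
$$\Erw Z\leq\sum_a\sqrt{dqNs_a}\leq\sqrt{dqN\cdot T\cdot2dn}\leq2dn\sqrt{qT/\Delta}\leq\frac23\eps n.$$
Finally, $Z$ is a function of $O(n)$ independent choices (the clauses and the additional uniform literals), each of which affects it by at most $2d$. By the bounded differences inequality, $Z\leq\frac23\eps n+o(n)$ whp.

Inserting this bound, (\ref{eqDL}), and (\ref{eqeL}) into (\ref{eqcount}), we obtain $|I'|\geq(1-2/q)|I|+\frac34\gamma|W|-\eps n$ whp. The assertion follows from (\ref{eqgamma}).
\qed\end{proof}

\begin{remark}
Lemma~\ref{Lemma_Gain} uses only two properties of the value vector $y$: each coordinate is uniform, and $\gamma$ satisfies the inequalities in (\ref{eqgamma}). Any other efficiently samplable distribution with these properties could take its place in $\mathrm H_t$. If the coordinates are pairwise independent, then $\gamma\leq q^{-2}$. This is why the construction stops at $\sqrt d$, as it must in view of (\ref{eqtheta}).
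\end{remark}

\section{Planting a Coloring}\label{Sec_Plant}

\subsection{The Construction}

We build one color class at a time. The uncolored part of the graph becomes sparser as it shrinks, and we adjust $q$ accordingly.

Let $j_0=\lceil\frac12\log_2d\rceil$. For $0\leq j<j_0$ put
$$b_j=2(1+c_0)\,2^{-j}d,$$
and let $q_j$ be the least prime with $q_j^t\geq4b_j$. Then $q_0\geq q_1\geq\cdots$, and Bertrand's postulate gives $q_j\leq2(4b_j)^{1/t}$. Note that $2^j<\sqrt d$ and hence $b_j\geq\sqrt d$. So for large $d$, all $q_j$ exceed $t$ and are large enough for $\mathrm H_t$ to apply.

\begin{Algo}\label{Alg_Plant}\upshape\texttt{Plant}\\
\emph{Input:} $n$.\quad
\emph{Output:} A multigraph $M^*$, disjoint independent sets, and a set $X$.
\begin{enumerate}
\item Draw the degree sequence of $M_0$ and a uniform configuration $\rho$. Let $X=V_0$.
\item For $j=0,\ldots,j_0-1$, repeat the following \emph{phase} $12q_j^{t-1}$ times.
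\begin{enumerate}
\item Expose $X$. Let $W=\{v\in X:\deg_X(v)\leq b_j\}$ and $I=\emptyset$.
\item Perform $q_j$ \emph{rounds}. In each, run \texttt{Exchange} with $q=q_j$, $b=b_j$, and a fresh planted formula, and replace $I$ by $I'$.
\item Output $I$ as a color class, and remove it from $X$.
\end{enumerate}
\item Output $X$ and the multigraph $M^*$ of the current configuration.
\end{enumerate}
\end{Algo}

By (E) and Lemma~\ref{Lemma_Uniform}, the assumptions of Sec.~\ref{Sec_One} hold at the start of every round. By (E), all color classes are independent in $M^*$.

It remains to choose $\Delta$. The total number of exposures depends only on $d$ and $t$, and each exposure multiplies $|\types|$ by at most $(q_0+1)^2$. So the number of types never exceeds a constant $T=T(d,t)$, which does not depend on $\Delta$. We put
$$\eps=\frac1{224\sqrt d\,q_0^t}\qquad\text{and}\qquad\Delta=\lceil9d^2q_0T/\eps^2\rceil.$$
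Then Lemma~\ref{Lemma_Gain} applies to every round. Clearly \texttt{Plant} runs in polynomial time.

\subsection{The Number of Colors}

The following lemma does not depend on any hypothesis.

\begin{lemma}\label{Lemma_Colors}
There is a constant $C_t$ such that whp.\ the following holds. If $M^*$ is simple and tame, then the output of \texttt{Plant} can be extended in polynomial time to a proper coloring of $M^*$ with at most $C_td^{1-1/t}$ colors.
\end{lemma}
\begin{proof}
The number of rounds is constant. Hence whp.\ the conclusion of Lemma~\ref{Lemma_Gain} holds in all of them. Assume that it does, and that $M^*$ is simple and tame. A phase with $q=q_j$ then ends with
\begin{equation}\label{eqphase}
|I|\geq\frac{3|W|}{8q^t}\sum_{i=0}^{q-1}\Big(1-\frac2q\Big)^i-q\eps n\geq\frac{|W|}{7q^{t-1}}-q\eps n,
\end{equation}
because the sum is at least $(1-\mathrm e^{-2})q/2$.

We claim that $|X|\leq2^{-j}n$ before the phases with index $j$, and that $|X|\leq2^{-j_0}n$ at the end. For $j=0$ this is trivial. Suppose that it holds for some $j<j_0$, and consider a phase with index $j$ that starts with $|X|>2^{-j-1}n$.

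The set $X$ is exposed at the start of the phase. By (E), it spans the same number of edges at that moment as it does in $M^*$. So (\ref{eqsparse}) shows that its average degree is at most $2^{-j}d+c_0\sqrt d\leq b_j/2$. Therefore
$$|W|\geq|X|/2\geq n/(4\sqrt d).$$
By the choice of $\eps$, we get $q\eps n\leq|W|/(56q^{t-1})$. Thus (\ref{eqphase}) gives
$$|I|\geq\frac{|W|}{8q^{t-1}}\geq\frac{|X|}{16q^{t-1}}.$$
Now $12q^{t-1}$ such phases would multiply $|X|$ by at most $\mathrm e^{-3/4}<1/2$. So in any case $|X|\leq2^{-j-1}n$ after the phases with index $j$, which proves the claim.

At the end we have $|X|\leq n/\sqrt d$. By (\ref{eqsparse}), every subset of $X$ has average degree at most $(1+c_0)\sqrt d$. Hence $X$ can be colored with at most $(1+c_0)\sqrt d+1$ new colors: repeatedly remove a vertex of minimum degree, and color greedily in the reverse order. By T2, the same procedure colors $V\setminus V_0$ with four more colors. The total number of colors is at most
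$$12\sum_{j\geq0}2^{t-1}\big(8(1+c_0)2^{-j}d\big)^{1-1/t}+(1+c_0)\sqrt d+5\leq C_td^{1-1/t}$$
for a suitable $C_t$, since $1-1/t\geq1/2$.
\qed\end{proof}

\subsection{Proof of Theorem \ref{Thm_Plant}}

The hypothesis enters only through the next lemma.

\begin{lemma}\label{Lemma_Hybrid}
If $\mathrm H_t$ holds, then $M^*$ and $M_0$ are indistinguishable.
\end{lemma}
\begin{proof}
Let $s$ be the total number of rounds, and let $M_i$ be the multigraph after $i$ rounds, so that $M_s=M^*$. Since $s$ is a constant, it suffices to show that $M_{i-1}$ and $M_i$ are indistinguishable for each $i$. Let $q$ be the prime used in round $i$. It does not depend on $n$ or on any random choice.

Let $\mathcal A$ be a randomized polynomial time algorithm. For each integer $0\leq g<\Delta$ we define an algorithm $\mathcal B_g$, whose input is a formula $\Phi$ with $N$ variables and $\Delta N$ clauses. It sets $n=\Delta N-g$ and runs \texttt{Plant} up to the start of round $i$. In doing so it generates the planted formulas itself, so it knows their secret assignments. It then performs steps 1 and 2 of \texttt{Exchange} with the formula $\Phi$; these steps need no assignment. Finally, it applies $\mathcal A$ to the resulting multigraph. (In the regular case, $\mathcal B_g$ rejects if $dn$ is odd.)

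If $\Phi$ is planted, then the multigraph passed to $\mathcal A$ is distributed as $M_i$, because steps 3--5 do not change the configuration. If $\Phi$ is random, then it is distributed as $M_{i-1}$, by (U) and part i.\ of Lemma~\ref{Lemma_Uniform}. Applying $\mathrm H_t$ to the finitely many algorithms $\mathcal B_g$, we conclude that $\mathcal A$ accepts $M_{i-1}$ and $M_i$ with probabilities that differ by $o(1)$.
\qed\end{proof}

\noindent\emph{Proof of Thm.~\ref{Thm_Plant}.}
Being simple and being tame are polynomial time properties. Hence Lemmata~\ref{Lemma_Hybrid} and~\ref{Lemma_Tame} give
\begin{align*}
\pr(M^*\text{ is simple})&=\pr(M_0\text{ is simple})+o(1)=\Omega(1),\\
\pr(M^*\text{ is simple but not tame})&=o(1).
\end{align*}
Call a run of \texttt{Plant} \emph{successful} if $M^*$ is simple and the greedy extension from Lemma~\ref{Lemma_Colors} yields at most $C_td^{1-1/t}$ colors in total. By that lemma and the second estimate above, the probability that $M^*$ is simple but the run is unsuccessful is $o(1)$.

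Let $\GG^*$ be the output of the first successful run in a sequence of independent runs. The expected number of runs is bounded, so ii.\ holds. For any randomized polynomial time algorithm $\mathcal A$, Lemma~\ref{Lemma_Hybrid} yields
\begin{align*}
\pr(\mathcal A\text{ accepts }\GG^*)
&=\frac{\pr(M^*\text{ is simple and }\mathcal A\text{ accepts }M^*)}{\pr(M^*\text{ is simple})}+o(1)\\
&=\frac{\pr(M_0\text{ is simple and }\mathcal A\text{ accepts }M_0)}{\pr(M_0\text{ is simple})}+o(1).
\end{align*}
The last quotient equals $\pr(\mathcal A\text{ accepts }\GG)$, which proves i.
\qed

\section{Certificates and Expected Running Times}\label{Sec_Algo}

In this section we assume $\mathrm H_2$. Let $c=\max\{C_2,1\}$, let $K=\lfloor c\sqrt d\rfloor$, and let $\GG^*$ be the graph from Thm.~\ref{Thm_Plant}. It is always $K$-colorable and is indistinguishable from $\GG$. Therefore:
\begin{quote}
\textbf{(A)}\quad Every polynomial time test that accepts all $K$-colorable graphs accepts $\GG$ whp.
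\end{quote}

\noindent\emph{Proof of Thm.~\ref{Thm_Main}.}
A $K$-colorable graph has an independent set of size at least $n/K$. For part i., apply (A) to the test $F(G)\geq n/K$. For part ii., apply it to the test $F(G)\leq K$.
\qed

\medskip\noindent\emph{Proof of Cor.~\ref{Cor_Cut}.}
Let $K'\leq2K$ be the least multiple of $k$ that is at least $K$. Given a proper $K'$-coloring of a graph $G$, split the colors at random into $k$ groups of equal size. Two distinct colors end up in different groups with probability
$$\Big(1-\frac1k\Big)\frac{K'}{K'-1}\geq1-\frac1k+\frac1{4K}.$$
Hence every $K$-colorable graph passes the test $F(G)\geq(1-\frac1k+\frac1{4K})e(V)$. By (A), so does $\GG$ whp. The assertion follows because $\GG$ has $dn/2+o(n)$ edges whp.
\qed

\medskip
Now let $\mathcal A$ be an algorithm whose expected running time on $\GG$ is $O(n^l)$. Say that $\mathcal A$ \emph{halts early} if it stops within $n^{l+1}$ steps. By Markov's inequality, $\mathcal A$ halts early on $\GG$ whp.

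\medskip\noindent\emph{Proof of Thm.~\ref{Thm_Approx}.}
Increasing $r$ slightly, we may assume that it is rational. Suppose that $\mathcal A$ always outputs an independent set of size at least $\alpha(G)/r$. Consider the test that rejects exactly if $\mathcal A$ halts early with a set of size less than $n/(rK)$. It accepts all $K$-colorable graphs. But $n/(rK)>2n\ln(d)/d$, so by (\ref{eqalpha}) it rejects $\GG$ whp. This contradicts (A).

For a coloring algorithm, reject exactly if $\mathcal A$ halts early and uses more than $rK$ colors. Since $rK<d/(2\ln d)$, we obtain the same contradiction.
\qed

\medskip\noindent\emph{Proof of Thm.~\ref{Thm_Decide}.}
Suppose that $\mathcal A$ decides $k$-colorability. Reject exactly if $\mathcal A$ halts early with the answer ``$\chi(G)>k$''. Since $k\geq K$, this test accepts all $K$-colorable graphs, and by (A) it accepts $\GG$ whp. As $\mathcal A$ halts early whp.\ and never errs, $\GG$ is $k$-colorable whp. By (\ref{eqalpha}), this is false if $k<d/(2\ln d)$.
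\qed

\section{Conclusion}

We have traced the gap between the \Lovasz\ number and the independence and chromatic numbers of sparse random graphs to pairwise independence in random formulas. The reduction is unconditional: certificates that beat (\ref{eqtheta}) by an unbounded factor would detect planted formulas with a linear number of clauses, whereas the known methods need about $N^{3/2}$. The hypothesis mentions no threshold, and yet it produces the correct exponent in $d=\Theta(k^2)$.

Several questions remain open. We do not obtain the sharp constant, which according to \cite{BBKMW} should correspond to $\sqrt d/2$ colors. The degree is fixed in our argument, because $\Delta$ has to exceed the number of types, and our bound on that number grows exponentially with $d$. The graph $\GG^*$ carries more hidden structure than the usual planted coloring model, so Thm.~\ref{Thm_Plant} does not settle the detection problem for that model. Finally, it would be interesting to replace $\mathrm H_2$ by a hypothesis on Boolean formulas, such as Feige's \cite{Feige}.

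\end{document}
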